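# The inverse spectral transform for the Korteweg–de Vries flow on L²(ℝ) and H⁻¹(ℝ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We integrate the Korteweg–de Vries equation by an inverse spectral transform for all real initial data in $H^{-1}(\mathbb R)$. The spectral datum is the Schrödinger operator together with the subspace of functions supported on a half-line. The flow keeps the operator fixed and moves the subspace by Airy functions of the operator. The solution is recovered from a least squares problem built from the two half-line Weyl functions. For data in $L^2(\mathbb R)$, where these functions are described by the Killip–Simon theorem, we also express the solution as a Fredholm determinant. This answers a question raised by Eckhardt and Kostenko. Finally, we show that no continuous transform of the classical, measure-valued kind can linearize the hierarchy on $L^2(\mathbb R)$ and be injective.

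## 1. Introduction

### 1.1. Main results

For a real distribution $q\in H^{-1}(\mathbb R)$, let $H=H_q=-\partial_x^2+q$ be the Schrödinger operator in $L^2(\mathbb R)$. Let $u$ be the solution of
$$u_t-6uu_x+u_{xxx}=0,\qquad u(\cdot,0)=q,\tag{1.1}$$
constructed by Killip and Vişan [14]. When $q\in L^2(\mathbb R)$, this is the solution of Bourgain [2].

For non-real $\lambda$, let $\psi_\pm(\lambda,\cdot)$ be the solution of $-\psi''+q\psi=\lambda\psi$ that is square integrable near $\pm\infty$ and equals one at zero. The half-line *Weyl functions* are $m_\pm(\lambda)=\pm\psi_\pm'(\lambda,0)$, where a quasi-derivative is meant if $q\notin L^2(\mathbb R)$ (see Section 2). They define the *Weyl matrix*
$$\mathcal M=-\frac{\mathbf e_+\mathbf e_-^\top+\mathbf e_-\mathbf e_+^\top}{2(m_++m_-)},\qquad \mathbf e_\pm=\binom{1}{\pm m_\pm}.\tag{1.2}$$
This is a matrix Herglotz–Nevanlinna function, and we denote its measure by $\Omega$.

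Killip and Simon [13] characterized the Weyl functions of square integrable half-line potentials by explicit conditions on their spectral measures. We write $\mathrm{KS}$ for this class of functions. Eckhardt and Kostenko [8, Section 1.2] observe that this theorem has not led to an integration of (1.1) on $L^2(\mathbb R)$, because suitable full-line spectral data were unknown. We supply such data.

For $t>0$ and $y\in\mathbb R$, introduce the entire function
$$F_{y,t}(\lambda)=\operatorname{Ai}\Bigl(-\frac{y+6t\lambda}{(6t)^{1/3}}\Bigr),\tag{1.3}$$
which is real and bounded on $\mathbb R$. Put $\mathcal K=L^2(-\infty,0)$ and
$$\mathcal K(x,t)=\overline{\operatorname{span}}\,\{F_{y,t}(H)g \mid y\le x,\ g\in\mathcal K\}\subseteq L^2(\mathbb R).\tag{1.4}$$

**Theorem I.** *Let $q\in H^{-1}(\mathbb R)$ be real and let $t>0$.*

*(i) There is a unitary operator $U_t$ such that $H_{u(\cdot,t)}=U_tHU_t^*$ and*
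$$U_t\,\mathcal K(x,t)=L^2(-\infty,x)\quad\text{for all }x\in\mathbb R.$$

*(ii) Fix $\kappa>0$ such that $-\kappa^2$ lies below the spectrum of $H$, and set*
$$N(x,t)=\sup\ \frac{\Bigl|\sum_j c_jF_{y_j,t}(-\kappa^2)\,\dfrac{m_-(\lambda_j)-m_-(-\kappa^2)}{\lambda_j+\kappa^2}\Bigr|^2}{\Bigl\|\sum_j c_j\,\dfrac{F_{y_j,t}(s)}{s-\lambda_j}\dbinom{m_-(\lambda_j)}{1}\Bigr\|_{L^2(\Omega)}^2}.\tag{1.5}$$
*The supremum runs over all finite families $c_j\in\mathbb C$, $y_j\le x$, $\lambda_j\in\mathbb C\setminus\mathbb R$ with non-zero denominator. Then $N$ is finite, and*
$$u=w_x+w^2-\kappa^2,\qquad w=\frac{N_{xx}}{2N_x}.\tag{1.6}$$

**Remark 1.1.**

(a) Formula (1.5) involves the initial datum only through $m_+$ and $m_-$. The variables $x$ and $t$ enter only through the Airy functions.

(b) The proof also gives a factorization $\operatorname{Ai}(-(6t)^{2/3}H)=U_t^*R_t$, where $R_t$ leaves every subspace $L^2(-\infty,x)$ invariant. In this sense, the Korteweg–de Vries flow is the QR flow of the Airy function.

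(c) Negative times are covered by the symmetry $(x,t)\mapsto(-x,-t)$ of (1.1).

Define the *spectral datum* $\mathcal S(q)=[H_q,\mathcal K]$ as the unitary equivalence class of the pair formed by the operator and the subspace. It has a model that depends only on $m_\pm$, namely multiplication by $s$ in $L^2(\Omega)$ together with the subspace
$$\overline{\operatorname{span}}\,\Bigl\{\frac1{s-\lambda}\binom{m_-(\lambda)}{1}\Bigm|\lambda\in\mathbb C\setminus\mathbb R\Bigr\}.\tag{1.7}$$

**Corollary I.** *The map $\mathcal S$ is injective on $H^{-1}(\mathbb R)$ and satisfies $\mathcal S(u(\cdot,t))=[H_q,\mathcal K(0,t)]$ for $t>0$. It maps $L^2(\mathbb R)$ bijectively onto the set of classes of models with $(m_+,m_-)\in\mathrm{KS}\times\mathrm{KS}$.*

For square integrable data, the solution can also be written in the classical determinant form. Let $q\in L^2(\mathbb R)$ and $h\ge2+20\|q\|_2^2$. Consider the curves
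$$\Gamma_j=\Bigl\{\xi+\frac{\mathrm i jh}{1+\xi^2}\Bigm|\xi\in\mathbb R\Bigr\},\quad j=1,2,\qquad \Sigma=\Gamma_2\cup(-\Gamma_1),$$
all oriented from left to right. With
$$f_\pm(k)=\frac{\mathrm ik-m_\pm(k^2)}{\mathrm ik+m_\pm(k^2)},$$
define a function $r$ on $\Sigma$ by
$$r(k)=\frac{f_-(k)}{1-f_+(k)f_-(k)}\ \text{ on }\Gamma_2,\qquad r(k)=-f_+(-k)\ \text{ on }-\Gamma_1.\tag{1.8}$$
We let this function evolve linearly and attach an integral operator to it:
$$r_{x,t}(k)=\mathrm e^{2\mathrm ikx+8\mathrm ik^3t}\,r(k),\qquad (K_{x,t}\varphi)(k)=\frac1{2\pi\mathrm i}\int_\Sigma\frac{r_{x,t}(l)\varphi(l)}{k+l}\,dl.\tag{1.9}$$

**Theorem II.** *Let $q\in L^2(\mathbb R)$ be real. For all $x,t\in\mathbb R$, the operator $K_{x,t}$ is Hilbert–Schmidt on $L^2(\Sigma;|k|^{-2}|dk|)$, and its Fredholm determinant*
$$\tau(x,t)={\det}_2(I-K_{x,t})\exp\Bigl(-\frac1{2\pi\mathrm i}\int_\Sigma\frac{r_{x,t}(l)}{2l}\,dl\Bigr)$$
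*is not zero. The solution of (1.1) is*
$$u(x,t)=-2\,\partial_x^2\log\tau(x,t).$$

The function $r_{0,t}$ determines $u(\cdot,t)$, but as a rule it differs from the function that (1.8) attaches to $u(\cdot,t)$. One might hope for a function-valued transform without this redundancy. The next result shows that there is no continuous one.

Classical scattering data can be viewed as a measure in the $k$-plane, formed by the reflection coefficient and the norming constants. The flows of the hierarchy are indexed by real odd polynomials $\vartheta$, and the flow $q\mapsto q^\vartheta$ multiplies this measure by $\mathrm e^{2\mathrm i\vartheta(k)}$.

**Proposition 1.2.** *Let $\mathcal D$ map multi-soliton potentials to complex Radon measures on $\mathbb C$, with $\mathcal D(q^\vartheta)=\mathrm e^{2\mathrm i\vartheta}\mathcal D(q)$ for all $q$ and $\vartheta$. If $\mathcal D$ is continuous from the $L^2$ topology to the vague topology, then it takes the same value on all translates of a soliton.*

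### 1.2. Completely integrable systems

The classical inverse scattering method [17] requires $(1+|x|)q\in L^1(\mathbb R)$. Without this condition, the reflection coefficient and the bound states need not determine the potential; see [1], and [24] for Jacobi matrices. Grudsky and Rybkin [11] removed the decay assumption at $-\infty$. Recently, Rybkin [21] treated data in $L^1\cap L^2$ supported on $(0,\infty)$ and identified general $L^2$ data as an obstacle for his approach.

The work closest to Theorem II is that of Kotani [16], which builds on the theory of Sato and Segal–Wilson [22]. The idea of evaluating the Weyl functions on a contour that approaches the real axis is due to him. His construction and its extension in [15] need asymptotic expansions of $m_\pm$ to several orders and produce smooth solutions, so they do not reach general $L^2$ data. Operators of the form (1.9) go back to Fokas and Ablowitz [9], and the determinant formula to Dyson [6]. Redundant pairs of reflection coefficients occur in [5].

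The model for Theorem I is the solution of the Toda lattice by the QR factorization of $\mathrm e^{tJ}$, due to Symes [23] and extended to infinite matrices in [4]. We are not aware of an earlier analogue for (1.1), even for Schwartz data. Theorem I plays a role similar to that of Gérard's explicit formula [10] for the Benjamin–Ono equation. A different use of Airy kernels, for the Kadomtsev–Petviashvili equation, appears in [19].

For smooth solutions, it is classical that the flow acts on Weyl functions through an entire matrix; Remling [20] uses this systematically. The mechanism behind Proposition 1.2, a finite phase shift caused by many small solitons, was exploited by Martel and Merle [18].

We take the existence of the flow from [14]. We do not treat the analogous problem for the Camassa–Holm equation, which is also raised in [8].

### 1.3. Outline of this article

Section 2 collects preliminaries. In Section 3, we construct the transfer matrix in time for $H^{-1}$ data, on which both theorems rest. Section 4 proves Theorem I and its corollary. Sections 5 and 6 prove Theorem II, and Section 7 proves Proposition 1.2.

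## 2. Preliminaries

We write $\lambda=k^2$ with $\eta=\operatorname{Im}k>0$, and $\theta=\theta(k)=kx+4k^3t$. A *ray* is a non-real half-line in the $\lambda$-plane starting at the origin.

Every real $q\in H^{-1}(\mathbb R)$ has a unique representation $q=\sigma'+\sigma$ with $\sigma\in L^2(\mathbb R)$, and $\|\sigma\|_2=\|q\|_{H^{-1}}$. With the quasi-derivative $\psi^{[1]}=\psi'-\sigma\psi$, the Schrödinger equation becomes
$$\psi'=\sigma\psi+\psi^{[1]},\qquad (\psi^{[1]})'=(\sigma-\sigma^2-\lambda)\psi-\sigma\psi^{[1]}.\tag{2.1}$$
Its fundamental matrix $S(\lambda,x)$ with $S(\lambda,0)=I$ has determinant one and is real entire of finite order in $\lambda$.

In Sections 2 to 4, we set $m_\pm=\pm\psi_\pm^{[1]}(\lambda,0)$. If $q\in L^2(\mathbb R)$, then $\sigma$ is continuous. Passing to ordinary derivatives then multiplies both vectors $\mathbf e_\pm$ by the same constant unimodular matrix, which changes neither (1.5) nor the class of the model (1.7).

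The operator $H$ is self-adjoint and bounded below [12]. We use the following standard facts [7].

**(W1)** The functions $m_\pm$ are Herglotz–Nevanlinna functions, and
$$\int_{-\infty}^0\psi_-(\lambda,x)\psi_-(\mu,x)\,dx=\frac{m_-(\lambda)-m_-(\mu)}{\lambda-\mu}.$$
Both $m_\pm$ and $\psi_\pm$ extend analytically to the real $\lambda$ below the spectrum of $H$, where $\psi_\pm>0$.

**(W2)** The kernel of $(H-\lambda)^{-1}$ is $-\psi_-(\lambda,x\wedge y)\,\psi_+(\lambda,x\vee y)/(m_++m_-)$.

**(W3)** Let $Y$ be the first row of $S$. The map $g\mapsto\hat g(s)=\int g(y)Y(s,y)^\top dy$ is unitary from $L^2(\mathbb R)$ onto $L^2(\Omega)$ and turns $H$ into multiplication by $s$. For $w=(H-\lambda)^{-1}g$, one has
$$\binom{w(x)}{w^{[1]}(x)}=\int\frac{S(s,x)\,d\Omega(s)\,\hat g(s)}{s-\lambda}.$$

**(W4)** The function $m_-$ is not meromorphic on $\mathbb C$. Indeed, the translates of a fixed test function have bounded energy, so the half-line operator does not have compact resolvent.

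We also need the following results of Killip and Vişan [14, Theorem 1.1 and Section 7]; see also [3]. The solution map of (1.1) extends from real Schwartz functions to a continuous map $\mathbb R\times H^{-1}\to H^{-1}$. Schwartz solutions with $\|q\|_{H^{-1}}\le M$ satisfy
$$\sup_{|t|\le t_0}\|u(\cdot,t)\|_{H^{-1}}+\int_{-t_0}^{t_0}\int_{-1}^1u^2\,dx\,dt\le C(M,t_0).\tag{2.2}$$

**Lemma 2.1.** *Let $E$ be an entire function.*

*(i) If $|E(z)|\le \mathrm e^{C(1+|z|^p)}/\operatorname{dist}(z,\Lambda)$, where $\Lambda$ is a finite union of Lipschitz graphs, then $E$ has finite order.*

*(ii) If $E$ has finite order and is bounded on every ray, then $E$ is constant.*

*Proof.* For (i), average the subharmonic function $|E|^{1/2}$ over unit discs. For (ii), apply the Phragmén–Lindelöf theorem in finitely many narrow sectors, and then Liouville's theorem. ∎

The operator $(Jg)(x)=\int_x^\infty \mathrm e^{2\mathrm ik(y-x)}g(y)\,dy$ satisfies $(Jg)'=-2\mathrm ikJg-g$. By Young's inequality,
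$$\|Jg\|_2\le\frac{\|g\|_2}{2\eta},\qquad \|Jg\|_2\le\frac{\|g\|_1}{2\sqrt\eta},\qquad \|Jg\|_\infty\le\frac{\|g\|_2}{2\sqrt\eta},\qquad \|Jg\|_\infty\le\|g\|_1.\tag{2.3}$$

**Lemma 2.2.** *Given $M,\delta>0$, there are constants $\kappa_0$ and $C$ such that the following holds whenever $\|q\|_{H^{-1}}\le M$, $|k|\ge\kappa_0$ and $\delta\le\arg k\le\pi-\delta$. One has $\psi_\pm=\exp(\pm\mathrm ikx+\int_0^x\ell_\pm)$ with $\|\ell_\pm\|_2\le C$. The functions $n_\pm=\ell_\pm-\sigma$ vanish at $\pm\infty$ and satisfy*
$$n_\pm'=\sigma\mp2\mathrm ik\ell_\pm-\ell_\pm^2,\qquad \|n_\pm\|_\infty\le C|k|^{1/2}.\tag{2.4}$$
*Moreover, $m_\pm=\mathrm ik\pm n_\pm(0)$ depends continuously on $q\in H^{-1}$, and $\|\ell_+\|_2\to0$ as $k\to\mathrm i\infty$.*

*Proof.* Consider the equation
$$\ell=\sigma+J\bigl[(2\mathrm ik-1)\sigma+\ell^2\bigr]$$
in $L^2(\mathbb R)$. For $|k|\ge1$, the terms containing $\sigma$ have norm at most $C_1=C_1(M,\delta)$ by (2.3). For $\eta\ge16C_1^2$, the right-hand side is a contraction of the ball of radius $2C_1$. Its fixed point depends continuously on $\sigma$, and (2.3) gives (2.4) and the continuity of $n_+(0)$.

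The function $\psi=\exp(\mathrm ikx+\int_0^x\ell)$ solves (2.1) with $\psi^{[1]}=(\mathrm ik+n_+)\psi$. It is square integrable near $+\infty$ because $\int_0^x\ell=O(\sqrt x)$, so it equals $\psi_+$. For $k=\mathrm i\kappa$, one has $2\kappa J\sigma\to\sigma$ in $L^2$ as $\kappa\to\infty$, which gives the last claim. The solution $\psi_-$ is treated in the same way, integrating from $-\infty$. ∎

## 3. The transfer matrix in time

**Proposition 3.1.** *Let $q\in H^{-1}(\mathbb R)$ be real and let $t\in\mathbb R$. There is a fundamental matrix $T(\lambda,x,t)$ of (2.1) for the potential $u(\cdot,t)$ with the following properties.*

*(i) It has determinant one and is real entire of finite order in $\lambda$. For $t=0$, it equals $S(\lambda,x)$.*

*(ii) The first component $\psi_\pm(\lambda,x,t)$ of $\Psi_\pm=T\mathbf e_\pm$ is square integrable near $x=\pm\infty$.*

*(iii) For fixed $x$, as $\lambda\to\infty$ on any ray,*
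$$\Psi_\pm(\lambda,x,t)=\mathrm e^{\pm\mathrm i\theta}\binom{1+o(1)}{\pm\mathrm ik(1+o(1))}.\tag{3.1}$$

*Proof.* A superscript $t$ marks quantities that belong to the potential $u(\cdot,t)$.

*Step 1: Schwartz data.* The equations
$$\psi_{xx}=(u-\lambda)\psi,\qquad \psi_t=(4\lambda+2u)\psi_x-u_x\psi$$
are compatible. Let $T(\lambda)$ map the vector $(\psi,\psi^{[1]})^\top$ of a joint solution at $(0,0)$ to the same vector at $(0,t)$. This matrix has determinant one and is real entire of order at most two, by Gronwall's lemma.

The Jost solutions, normalized by $\psi\sim\mathrm e^{\pm\mathrm i\theta}$ as $x\to\pm\infty$, are joint solutions [17]. Hence
$$T\mathbf e_\pm=d_\pm\mathbf e_\pm^t\tag{3.2}$$
for some scalar functions $d_\pm$. In the region of Lemma 2.2,
$$d_+=\exp\Bigl(4\mathrm ik^3t-\int_0^\infty\ell_+^t+\int_0^\infty\ell_+\Bigr).$$
Integrating (2.4) gives
$$2\mathrm ik\int_0^\infty\ell_+=\int_0^\infty\sigma+n_+(0)-\int_0^\infty\ell_+^2,$$
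and likewise at time $t$. The last two terms are $O(|k|^{1/2})$.

For the first term, note that $\int_0^\infty\sigma=\int\min(1,\mathrm e^y)q(y)\,dy$. Choose a smooth function $\phi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Then $\min(1,\mathrm e^y)-\phi$ belongs to $H^1(\mathbb R)$, and
$$\frac d{dt}\int\phi u\,dy=\int(\phi'''u-3\phi'u^2)\,dy.$$
By (2.2), the difference $\int_0^\infty(\sigma^t-\sigma)$ is therefore bounded in terms of $t$ and $\|q\|_{H^{-1}}$.

Taking determinants in (3.2) gives $d_+d_-=(m_++m_-)/(m_+^t+m_-^t)$. We conclude that
$$d_\pm=\mathrm e^{\pm4\mathrm ik^3t}\bigl(1+O(|k|^{-1/2})\bigr)\tag{3.3}$$
in the region of Lemma 2.2, uniformly for $q$ in bounded subsets of $H^{-1}$.

*Step 2: A uniform bound.* Take $\delta=\pi/16$. By (3.2) and (3.3),
$$\|T(\lambda)\|\le C\mathrm e^{C|\lambda|^{3/2}}\tag{3.4}$$
for $|\lambda|\ge\kappa_0^2$ and $|\arg\lambda|\ge\pi/8$. If $L$ is large, this set contains the complement of the sector $|\arg(\lambda+L)|<\pi/8$.

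The sector has opening $\pi/4$, and $T$ has order at most two. So the Phragmén–Lindelöf theorem applies there to $T(\lambda)\exp(-C'(\lambda+L)^{3/2})$ with $C'$ large. Thus (3.4) holds on all of $\mathbb C$, with $C$ depending only on $t$ and on a bound for $\|q\|_{H^{-1}}$.

*Step 3: General data.* Approximate $q$ in $H^{-1}$ by Schwartz functions. The solutions at time $t$ converge in $H^{-1}$. By (3.4) and Montel's theorem, a subsequence of the matrices $T(\lambda)$ converges locally uniformly.

By Lemma 2.2, the limit satisfies (3.2) and (3.3) for large $k$ in every sector $\delta\le\arg k\le\pi-\delta$. By analytic continuation, (3.2) then holds for all non-real $\lambda$.

Put $T(\lambda,x,t)=S^t(\lambda,x)T(\lambda)$. Properties (i) and (ii) are clear. Moreover,
$$\Psi_\pm=d_\pm\exp\Bigl(\pm\mathrm ikx+\int_0^x\ell^t_\pm\Bigr)\binom{1}{\pm\mathrm ik+n_\pm^t(x)}.$$
Integrating (2.4) over $(0,x)$ shows that $\int_0^x\ell_\pm^t=O(|k|^{-1/2})$, which proves (iii). ∎

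## 4. Proof of Theorem I

### 4.1. A common spectral representation

Since $\det(\Psi_-,\Psi_+)=m_++m_-$, the Weyl matrix of $u(\cdot,t)$ at the base point $x$ is
$$\mathcal M_{x,t}=-\frac{\Psi_+\Psi_-^\top+\Psi_-\Psi_+^\top}{2(m_++m_-)}=T\mathcal MT^\top.$$
By Stieltjes inversion, its measure is $T\,d\Omega\,T^\top$.

Let $Y_t(s,y)$ be the first row of $T(s,y,t)$. It follows from (W3) that
$$(\mathcal F_th)(s)=\int h(y)Y_t(s,y)^\top dy$$
defines a unitary map from $L^2(\mathbb R)$ onto $L^2(\Omega)$, which turns $H_{u(\cdot,t)}$ into multiplication by $s$. We define
$$U_t=\mathcal F_t^{-1}\mathcal F_0,$$
so that $H_{u(\cdot,t)}=U_tHU_t^*$.

For $v\in L^2(\Omega)$, set
$$(C_{x,t}v)(\lambda)=\int\frac{T(s,x,t)\,d\Omega(s)\,v(s)}{s-\lambda}.$$
If $v=\mathcal F_th$, then (W2) and (W3) give
$$C_{x,t}v=-\frac{1}{m_++m_-}\Bigl(\Psi_-\int_x^\infty h\,\psi_+(\lambda,\cdot,t)+\Psi_+\int_{-\infty}^xh\,\psi_-(\lambda,\cdot,t)\Bigr),\tag{4.1}$$
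where $\Psi_\pm$ is evaluated at $(\lambda,x,t)$.

**Lemma 4.1.** *Let $v=\mathcal F_th$.*

*(i) The function $h$ vanishes on $(x,\infty)$ if and only if $C_{x,t}v$ is a multiple of $\Psi_+$ for all non-real $\lambda$. It vanishes on $(-\infty,x)$ if and only if $C_{x,t}v$ is a multiple of $\Psi_-$ for all non-real $\lambda$.*

*(ii) On every ray, the two components of $C_{x,t}v$ are $O(|k|^{-3/2})$ and $O(|k|^{-1/2})$, respectively.*

*(iii) Let $F$ be entire of finite order and bounded on $\mathbb R$. For any two points $p=(x,t)$ and $p'=(x',t')$, the function*
$$C_p(Fv)-F\,T(\cdot,p)\,T(\cdot,p')^{-1}C_{p'}v$$
*is entire of finite order.*

*Proof.* By Stieltjes inversion, $C_{x,t}v\equiv0$ implies $v=0$. Applying this to the restrictions of $h$ to the two half-lines and using (4.1) proves (i).

By the Cauchy–Schwarz inequality, the $j$-th component satisfies
$$|(C_{x,t}v)_j|^2\le\|v\|^2\,\frac{\operatorname{Im}(\mathcal M_{x,t})_{jj}}{\operatorname{Im}\lambda}.$$
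Together with (3.1), this proves (ii). It also gives $|C_{x,t}v|\le C(1+|\lambda|)/|\operatorname{Im}\lambda|$ for all non-real $\lambda$.

For (iii), split both integrals into the part over a compact interval and the rest. The rest is analytic across the interior of the interval. The parts over the interval combine into one integral whose numerator vanishes at $s=\lambda$, so their contribution is entire. The order is finite by Lemma 2.1 (i). ∎

### 4.2. The Airy multipliers

Fix $t>0$ and write $F_y=F_{y,t}$. Recall that
$$\operatorname{Ai}(z)\sim\frac{\mathrm e^{-\frac23z^{3/2}}}{2\sqrt\pi\,z^{1/4}}$$
as $z\to\infty$ with $|\arg z|\le\pi-\varepsilon$. For $z=-(6t)^{-1/3}(y+6tk^2)$, one has $\frac23z^{3/2}=\mathrm i(ky+4k^3t)+O(1/k)$. On every ray, we thus have the two-sided estimate
$$|F_y(k^2)|\asymp|k|^{-1/2}\,\bigl|\mathrm e^{-\mathrm i(ky+4k^3t)}\bigr|.\tag{4.2}$$
Consequently, $F_y$ cancels the exponential factor of $\Psi_+$ in every non-real direction at once.

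*Proof of Theorem I. Step 1: Inclusion.* Let $g\in L^2(-\infty,z)$, let $y+z\le x$, and put $v=\mathcal F_0g$. By Lemma 4.1 and (3.1),
$$C_{z,0}v=\gamma\,\Psi_+(\cdot,z,0),\qquad \gamma\,\mathrm e^{\mathrm ikz}=O(|k|^{-3/2})\ \text{ on rays}.$$
By Lemma 4.1 (iii), the function
$$C_{x,t}(F_yv)-F_y\,\gamma\,\Psi_+(\cdot,x,t)$$
is entire of finite order.

On rays, its first term tends to zero by Lemma 4.1 (ii). Its second term is $O(|k|^{-1}|\mathrm e^{\mathrm ik(x-y-z)}|)$ by (3.1) and (4.2). Lemma 2.1 shows that the function vanishes identically.

Hence $h=U_tF_y(H)g$ vanishes on $(x,\infty)$, by Lemma 4.1 (i). Comparing coefficients in (4.1) gives
$$\int_{-\infty}^xh\,\psi_-(\lambda,\cdot,t)=F_y(\lambda)\int_{-\infty}^zg\,\psi_-(\lambda,\cdot).\tag{4.3}$$
The choice $z=0$ yields $U_t\mathcal K(x,t)\subseteq L^2(-\infty,x)$. The choice $y=0$, $z=x$ proves Remark 1.1 (b).

*Step 2: Density.* Let $h\in L^2(-\infty,x)$ be orthogonal to $U_t\mathcal K(x,t)$, and put $v=\mathcal F_th$. For every $y\le x$, the function $\mathcal F_0^{-1}(F_yv)$ is orthogonal to $\mathcal K$. So $C_{0,0}(F_yv)=\gamma_y\mathbf e_-$, with $\gamma_y=O(|k|^{-3/2})$ on rays.

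Write $T=T(\cdot,x,t)$. By Lemma 4.1 (iii), the functions
$$E_y=\gamma_y\mathbf e_--F_y\,T^{-1}C_{x,t}v$$
are entire of finite order. Therefore
$$F_yE_x-F_xE_y=(F_y\gamma_x-F_x\gamma_y)\,\mathbf e_-$$
is entire. It must vanish identically, since otherwise $m_-$ would be meromorphic, contrary to (W4).

The functions $F_y$ with $y\le x$ have no common zero, so $E_x/F_x=E_y/F_y$ is entire. As a quotient of entire functions of finite order, it has finite order. The same is true of
$$E=TE_x/F_x=\frac{\gamma_x}{F_x}\Psi_--C_{x,t}v.$$
By (3.1), (4.2) and Lemma 4.1 (ii), the first component of $E$ tends to zero on rays and the second is bounded on rays. Thus $E=(0,c)^\top$ for a constant $c$.

On rays, we find
$$c=\frac{\det(\Psi_-,E)}{\psi_-(\lambda,x,t)}=-\frac{\det(\Psi_-,C_{x,t}v)}{\psi_-(\lambda,x,t)}=O(|k|^{-1/2}).$$
Hence $E=0$, and $C_{x,t}v$ is a multiple of $\Psi_-$. By Lemma 4.1 (i), $h$ vanishes on $(-\infty,x)$, so $h=0$. This proves part (i).

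*Step 3: Reconstruction.* By (W1), identity (4.3) extends to $\lambda=-\kappa^2$. The function $\psi=\psi_-(-\kappa^2,\cdot,t)$ is a non-zero real multiple of a positive solution of $-\psi''+u(\cdot,t)\psi=-\kappa^2\psi$.

At $(x,t)=(0,0)$, formula (4.1) gives
$$\int_{-\infty}^0h\,\psi_-(\lambda,\cdot)=-\int\frac{(m_-(\lambda),1)\,d\Omega(s)\,(\mathcal F_0h)(s)}{s-\lambda}.$$
Let $g_\lambda$ be the restriction of $\psi_-(\lambda,\cdot)$ to $(-\infty,0)$. The last identity says that
$$\mathcal F_0g_\lambda=-\frac{1}{s-\lambda}\binom{m_-(\lambda)}{1}.$$
The functions $g_\lambda$ span a dense subspace of $\mathcal K$, by (4.1) and Lemma 4.1 (i). This justifies the model (1.7).

By part (i), the vectors $h=\sum_jc_jU_tF_{y_j}(H)g_{\lambda_j}$ with $y_j\le x$ are dense in $L^2(-\infty,x)$. The denominator in (1.5) is $\|h\|_2^2$. By (4.3) and (W1), the numerator is $|\int h\psi|^2$. Consequently,
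$$N(x,t)=\int_{-\infty}^x\psi(y)^2\,dy.$$
It follows that $w=\psi'/\psi$, and (1.6) is the Riccati equation for $\psi$. ∎

*Proof of Corollary I.* The evolution law is Theorem I (i) with $x=0$.

Suppose that a unitary operator $W$ satisfies $WH_q=H_{\tilde q}W$ and $W\mathcal K=\mathcal K$. Then $W$ maps $\mathcal K(x,t)$ onto the corresponding subspace for $\tilde q$. So $\tilde U_tWU_t^*$ maps every $L^2(-\infty,x)$ onto itself, and is therefore multiplication by a unimodular function.

This operator intertwines the resolvents of $H_{u(\cdot,t)}$ and $H_{\tilde u(\cdot,t)}$. Below the spectrum, both resolvents have positive kernels, so the kernels coincide. Thus $u(\cdot,t)=\tilde u(\cdot,t)$ for all $t>0$, and $q=\tilde q$ by continuity.

The last claim follows because $q\mapsto(m_+,m_-)$ maps $L^2(\mathbb R)$ onto $\mathrm{KS}\times\mathrm{KS}$. ∎

## 5. Reflection coefficients near the real axis

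From now on, $q\in L^2(\mathbb R)$, and $m_\pm$ and $\mathbf e_\pm$ are defined with ordinary derivatives. We multiply $T$ on the right by the corresponding constant unimodular matrix, so that $\Psi_\pm=T\mathbf e_\pm$ is unchanged.

**Lemma 5.1.** *The functions $f_\pm$ are analytic on and above $\Gamma_1$, and there $|f_\pm|\le\frac12$. They tend to zero on rays, and $kf_\pm\in L^2(\Gamma_j)$ for $j=1,2$.*

*Proof.* By reflection, it suffices to treat $f_+$. We may replace $q$ by zero on $(-\infty,0)$. On and above $\Gamma_1$, one has $\eta|k|^2\ge h/2$, and so
$$\varepsilon=\frac{\|q\|_2}{4|k|\sqrt\eta}<\frac1{10}.$$
By (2.3), the right-hand side of
$$f=\frac1{2\mathrm ik}J\bigl[q(1+f)^2\bigr]$$
is a contraction of the ball $\|f\|_\infty\le\frac12$. The fixed point is analytic in $k$, satisfies $\|f\|_\infty\le\frac94\varepsilon$, and belongs to $L^2(\mathbb R)$.

The function $\ell=\mathrm ik(1-f)/(1+f)$ solves $\ell'+\ell^2=q-k^2$, and $\ell-\mathrm ik\in L^2(\mathbb R)$. Hence $\exp\int_0^x\ell$ is the Weyl solution, and $f_+(k)=f(0)$. This proves all claims except the last.

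Put $f_0=Jq/(2\mathrm ik)$, so that $f-f_0=J[q(2+f)f]/(2\mathrm ik)$. Since $\|q(2+f)f\|_1\le\frac52\|q\|_2\|f\|_2$, the bounds (2.3) give
$$\|f-f_0\|_2\le\tfrac52\varepsilon\|f\|_2,\qquad |f(0)-f_0(0)|\le5\varepsilon\sqrt\eta\,\|f\|_2.$$
The first inequality yields $\|f\|_2\le\frac43\|f_0\|_2$. The second then yields
$$2|kf_+(k)|\le|(Jq)(0)|+\sqrt\eta\,\|Jq\|_2.$$

Let $\tilde q(s)=\int_0^\infty q(y)\mathrm e^{2\mathrm isy}dy$. Then $(Jq)(0)=\tilde q(k)$ is the Poisson integral of $\tilde q$. Jensen's inequality for the first term and Plancherel's theorem for the second give
$$|kf_+(k)|^2\le C\int_{\mathbb R}\frac{\eta}{|k-s|^2}\,|\tilde q(s)|^2\,ds.$$
Finally, $\int_{\Gamma_j}\eta|k-s|^{-2}|dk|$ is bounded uniformly in $s\in\mathbb R$. Indeed, $\eta$ is comparable to $(1+s^2)^{-1}$ for $|\operatorname{Re}k-s|\le1$ and is bounded elsewhere. ∎

## 6. Proof of Theorem II

*Step 1: Operator bounds.* The function $\operatorname{Im}\theta$ is bounded on $\Sigma$, locally uniformly in $(x,t)$. By Lemma 5.1, the function $kr_{x,t}$ therefore belongs to $L^2(\Sigma)$ and depends continuously on $x$ in this space.

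The sets $\Sigma$ and $-\Sigma$ consist of Lipschitz graphs at vertical distance at least $h/(1+\xi^2)$ from each other. Hence
$$|k+l|\ge c\bigl(|\operatorname{Re}(k+l)|+(1+|l|)^{-2}\bigr),\qquad k,l\in\Sigma.$$
Treating the parts $|k+l|\le|l|/2$ and $|k+l|>|l|/2$ separately, we obtain
$$\sup_{l\in\Sigma}\int_\Sigma\frac{|dk|}{|k|^2|k+l|^2}<\infty.$$

Let $\mathcal H=L^2(\Sigma;|k|^{-2}|dk|)$, and let $\mathcal B\subset\mathcal H$ be the space of bounded continuous functions on $\Sigma$. The last estimate and the Cauchy–Schwarz inequality give
$$\|K_{x,t}\|_{\mathrm{HS}(\mathcal H)}+\|K_{x,t}\|_{\mathcal B\to\mathcal B}+\|r_{x,t}\|_{L^1(\Sigma)}\le C\|kr_{x,t}\|_{L^2(\Sigma)}.\tag{6.1}$$
Truncating $r$ to compact sets shows that $K_{x,t}$ is also compact on $\mathcal B$.

*Step 2: Solutions of the integral equation.* Let $a_0\in\{0,1\}$, and suppose that $\varphi\in\mathcal B$ solves $\varphi=a_0+K_{x,t}\varphi$. For $k\in\mathbb C\setminus(-\Sigma)$, define
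$$X(k)=a_0+\frac1{2\pi\mathrm i}\int_\Sigma\frac{r_{x,t}(l)\varphi(l)}{k+l}\,dl,\qquad \Phi(k)=\mathrm e^{\mathrm i\theta(k)}X(k).$$
Then $X=\varphi$ on $\Sigma$, and $X(\pm k)\to a_0$ on rays.

The density of this Cauchy integral is analytic along $\Sigma$. By the Plemelj formulas, $\Phi$ has continuous boundary values with
$$\Phi_{\rm above}(k)-\Phi_{\rm below}(k)=f_+(k)\Phi(-k),\qquad k\in\Gamma_1,$$
$$\Phi_{\rm below}(-k)-\Phi_{\rm above}(-k)=\frac{f_-}{1-f_+f_-}(k)\,\Phi(k),\qquad k\in\Gamma_2.$$

Put $A=\Phi$ between $-\Gamma_2$ and $\Gamma_1$, and extend $A$ successively by
$$A(-k)=\Phi(-k)-\frac{f_-}{1-f_+f_-}(k)\,\Phi(k)\quad\text{for $k$ above }\Gamma_2,$$
$$A(k)=\Phi(k)-f_+(k)A(-k)\quad\text{for $k$ above }\Gamma_1.$$
The jumps cancel, so $A$ is entire. It has finite order by Lemma 2.1 (i).

Write $A(k)=a(k^2)+\mathrm ikb(k^2)$. For $k$ above $\Gamma_2$, the two defining relations become
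$$\Phi(k)=(1+f_+)\,(a,b)\,\mathbf e_+,\qquad \Phi(-k)=\frac{1+f_-}{1-f_+f_-}\,(a,b)\,\mathbf e_-.\tag{6.2}$$
The row vector $(\tilde a,\tilde b)=(a,b)T(\cdot,x,t)^{-1}$ is entire of finite order. By (6.2), it satisfies
$$(\tilde a,\tilde b)\Psi_\pm=\mathrm e^{\pm\mathrm i\theta}(a_0+o(1))$$
on rays. In view of (3.1), this means that $\tilde a\to a_0$ and $\tilde b\to0$ on rays. Lemma 2.1 (ii) gives $(\tilde a,\tilde b)=(a_0,0)$, that is,
$$(a,b)=a_0\,(1,0)\,T(\cdot,x,t).\tag{6.3}$$

*Step 3: Invertibility.* If $a_0=0$, then (6.3) gives $A=0$, hence $\Phi=0$ and $\varphi=0$. By the Fredholm alternative, $I-K_{x,t}$ is invertible on $\mathcal B$.

Its range in $\mathcal H$ is therefore dense. Since $K_{x,t}$ is compact on $\mathcal H$, the operator $I-K_{x,t}$ is invertible on $\mathcal H$ too. Thus $\tau(x,t)\ne0$.

*Step 4: The solution.* Now take $a_0=1$, so that $\varphi=(I-K_{x,t})^{-1}1$, and put
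$$P(x,t)=\int_\Sigma r_{x,t}(l)\varphi(l)\,dl.$$
This is a continuous function of $x$. By dominated convergence,
$$X(\mathrm i\kappa)=1-\frac{P(x,t)}{2\pi\kappa}+o(\kappa^{-1}),\qquad\kappa\to\infty,$$
locally uniformly in $x$.

By (6.2) and (6.3), one has $\Phi(k)=(1+f_+(k))\psi_+(k^2,x,t)$. Hence $\partial_x\log X(\mathrm i\kappa)=\ell$, where $\ell=\ell_+^t$ is the function from Lemma 2.2 at $k=\mathrm i\kappa$. Equation (2.4) reads $-2\kappa\ell=u-\ell'-\ell^2$, and $\|\ell\|_2\to0$. Letting $\kappa\to\infty$, we obtain, in the sense of distributions,
$$u(\cdot,t)=\frac1\pi\,\partial_xP(\cdot,t).\tag{6.4}$$

*Step 5: The determinant.* It remains to show that $\partial_x\log\tau=-P/(2\pi)$.

First replace $r$ by its restriction to a large compact subset of $\Sigma$, and let the operators act on this subset. The kernel is then analytic in $k$ near the subset. So $K=K_{x,t}$ is of trace class, and $\tau=\det(I-K)$.

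Let $Z$ be multiplication by $k$. Since $2l=(l+k)+(l-k)$, we have
$$\partial_xK=\mathrm i[K,Z]+Q,\qquad Q\varphi=\frac1{2\pi}\int r_{x,t}(l)\varphi(l)\,dl,$$
where $Q$ has rank one. The commutator does not contribute to the trace, so
$$\partial_x\log\tau=-\operatorname{tr}\bigl((I-K)^{-1}Q\bigr)=-\frac{P}{2\pi}.$$
By (6.1), Step 3 and the continuity of ${\det}_2$, both $\tau$ and $P$ converge locally uniformly in $x$ as the truncation is removed. The identity therefore persists. Together with (6.4), it proves the theorem. ∎

## 7. Proof of Proposition 1.2

The multi-soliton with distinct parameters $\kappa_0,\dots,\kappa_n>0$ and constants $c_0,\dots,c_n>0$ is
$$q=-2\partial_x^2\log\sum_{I\subseteq\{0,\dots,n\}}\ \prod_{j\in I}c_j\mathrm e^{-2\kappa_jx}\prod_{\substack{i,j\in I\\ i<j}}\Bigl(\frac{\kappa_i-\kappa_j}{\kappa_i+\kappa_j}\Bigr)^2.$$
It satisfies $\|q\|_2^2=\frac{16}3\sum_j\kappa_j^3$. The potential $q^\vartheta$ is obtained by replacing $c_j$ with $c_j\mathrm e^{2\mathrm i\vartheta(\mathrm i\kappa_j)}$.

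Every real multiple of $k\prod_j(k^2+\kappa_j^2)$ leaves $q$ fixed. Hence $\mathcal D(q)$ is supported on the set $\{0,\pm\mathrm i\kappa_0,\dots,\pm\mathrm i\kappa_n\}$.

Fix a soliton $s$ with parameters $\kappa_0$ and $c_0$. For large $n$, choose distinct $\kappa_1,\dots,\kappa_n\in[1/n,2/n]$ with sum $3/2$. As $c_1,\dots,c_n\to0$, the potential $q$ converges locally uniformly to $s$. As $c_1,\dots,c_n\to\infty$, it converges locally uniformly to the soliton with constant
$$c_0\prod_{j\ge1}\Bigl(\frac{\kappa_0-\kappa_j}{\kappa_0+\kappa_j}\Bigr)^2.$$
In both cases, the squared $L^2$ distance to the limit tends to $\frac{16}3\sum_{j\ge1}\kappa_j^3=O(n^{-2})$. The product tends to $\mathrm e^{-6/\kappa_0}\neq1$ as $n\to\infty$.

By polynomial interpolation, we thus find multi-solitons $q_n$ and real odd polynomials $\vartheta_n$ with $\vartheta_n(\mathrm i\kappa_0)=0$ such that
$$q_n\to s,\qquad q_n^{\vartheta_n}\to s(\cdot+a)\qquad\text{in }L^2(\mathbb R),$$
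for some $a\ne0$.

The measures $\mathcal D(q_n)$ and $\mathcal D(q_n^{\vartheta_n})$ agree on the set $|k|>2/n$. By continuity, $\mathcal D(s)$ agrees with $\mathcal D(s(\cdot+a))=\mathrm e^{2\mathrm iak}\mathcal D(s)$ away from zero. So $\mathcal D(s)$ has no mass at $\pm\mathrm i\kappa_0$ and is a multiple of $\delta_0$. Such a measure is unchanged by multiplication with $\mathrm e^{2\mathrm ikx}$ for every $x$, which proves the claim. ∎
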